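\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{terminology}[theorem]{Terminology}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{example}[theorem]{Example}

\newcommand{\sO}{\mathcal O}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sV}{\mathcal V}
\newcommand{\sW}{\mathcal W}
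\newcommand{\sX}{\mathcal X}
\newcommand{\sY}{\mathcal Y}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ch}{ch}

\title{Finite torsors and flat sheaves over strongly $F$-regular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a variety with strongly $F$-regular singularities. We prove that there
is a largest tame Artin stack $\sX$ that has coarse space $X$ and agrees with $X$
in codimension one. Its stabilizer at a closed point $x$ has order at most
$1/s(\sO_{X,x})$. Every torsor over the regular locus under a finite flat
$X$-group scheme extends to $\sX$. If $X$ is projective, every strongly semistable
reflexive sheaf with vanishing Chern numbers is a vector bundle on $\sX$. These are
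positive characteristic counterparts of theorems of Greb, Kebekus and Peternell.
We also construct maximal covers of BCM-regular germs in mixed characteristic,
which answers a question of Vial.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

D.~Greb, S.~Kebekus and T.~Peternell showed that a complex KLT variety has a
quasi-\'etale cover on which all \'etale covers of the regular locus extend
\cite{GKP}. In the projective case, they deduced that semistable reflexive sheaves
with vanishing Chern numbers become locally free on that cover. This is what allows
the theory of flat bundles to be used on the singular varieties of the minimal model
program.

In characteristic $p>0$, the role of KLT singularities is played by strongly
$F$-regular ones. Their local \'etale fundamental groups are finite \cite{CST}, and
maximal quasi-\'etale covers exist globally \cite{BCGST}. However, \'etale covers do
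not detect torsors under infinitesimal groups, and they do not make flat sheaves
locally free. A divisorial sheaf of local index $p$ already shows this.
J.~Carvajal-Rojas therefore asked for a cover of a strongly $F$-regular germ over
which \emph{all} finite torsors extend. He constructed one for groups with solvable
neutral component, and named global results as a further aim \cite{CR}. Recently,
C.~Vial removed the solvability hypothesis \cite[Theorem C]{Via}.

The global problem cannot be approached by copying the \'etale statement, because a
chain of quasitorsors need not consist of torsors from some point on
\cite[Example 7.7]{Via2}. We are led to the following question.

\begin{question}\label{q}
Is there a single object over a strongly $F$-regular variety on which all finite
torsors and all flat sheaves of the regular locus extend?
\end{question}

\begin{setup}\label{setup}
Let $k$ be an algebraically closed field of characteristic $p>0$. Let $X$ be a
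$k$-variety of dimension $d$ whose local rings are strongly $F$-regular. We write
$s(x)$ for the $F$-signature of $\sO_{X,x}$. An open set is \emph{big} if its
complement has codimension at least $2$.
\end{setup}

\begin{terminology}
An \emph{orbifold cover} of $X$ is a normal integral algebraic stack $\sY$ of finite
type over $k$, with finite inertia and linearly reductive stabilizers, together with
a coarse moduli map $\sY\to X$ that is an isomorphism over a big open. Morphisms are
taken over $X$. The stabilizers are allowed to be nonreduced.
\end{terminology}

We answer Question~\ref{q} affirmatively.

\begin{mainthm}[Theorem~\ref{maximal}, Corollaries~\ref{torsors} and~\ref{flat}]
Work in Setup~\ref{setup}. There is a unique orbifold cover $\sX\to X$ that maps to
every other one. Its stabilizer at a closed point $x$ has order at most $1/s(x)$.
Moreover, for every big open $U\subset X_{\mathrm{reg}}$:
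\begin{enumerate}
\item If $G$ is a finite flat group scheme over $X$, restriction is an equivalence
between $G$-torsors over $\sX$ and $G$-torsors over $U$.
\item Let $X$ be projective, $H$ ample, and $\sE$ a strongly $H$-semistable reflexive
sheaf with $\ch_1(\sE)\cdot H^{d-1}=\ch_2(\sE)\cdot H^{d-2}=0$. Then $\sE|_U$
extends to a vector bundle on $\sX$.
\item Let $f\colon Y\to X$ be a projective alteration and $\sE$ a vector bundle on
$U$. If $f^*\sE$ extends to a vector bundle on $Y$ that is numerically flat on the
fibers of $f$, then $\sE$ extends to a vector bundle on $\sX$.
\end{enumerate}
\end{mainthm}

The Chern numbers in (2) are those defined by A.~Langer on normal varieties
\cite{La1}. There is no restriction on $p$ or $d$, and no resolution of singularities
is used.

We now outline the paper. A bound on the stabilizers does not by itself produce
$\sX$, since a tower of orbifold covers might keep acquiring stabilizers at new
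points. In Section~\ref{s3} we show that a new stabilizer forces a definite drop in
the $F$-signature.

\begin{thmA}[Theorem~\ref{drop}]
Let $h\colon\sY'\to\sY$ be a morphism of orbifold covers, and let $\eta\in X$
specialize to a closed point $x$. If $h$ is an isomorphism near $\eta$ but not near
$x$, then $s(\eta)\geq 2s(x)$.
\end{thmA}

Semicontinuity of the $F$-signature then makes every tower stop; this use of
semicontinuity is modeled on \cite{BCGST}. Part (1) follows from Vial's theorem that
quasitorsors over splinters have linearly reductive stabilizers.

The sheaves in (2) and (3) need not come from a finite torsor over $U$. In
Section~\ref{s5} we prove that they do so \'etale locally. The key condition is that
the reflexive Frobenius pullbacks stay uniformly close to free modules. We call such
sheaves \emph{Frobenius bounded}; see Definition~\ref{fb}.

\begin{thmB}[Theorem~\ref{criterion}]
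A reflexive sheaf on $X$ comes from a vector bundle on $\sX$ if and only if it is
Frobenius bounded at every closed point.
\end{thmB}

The proof counts direct summands of Frobenius pushforwards, in the spirit of
\cite{DS,Mar}. If ramification is allowed, the stack can be replaced by a variety.

\begin{thmC}[Theorem~\ref{scheme}]
If $X$ is quasi-projective, there is a finite surjection $Z\to X$ from a strongly
$F$-regular variety over which all torsors and sheaves in the Main Theorem extend to
torsors and vector bundles.
\end{thmC}

Finally, Vial asks in \cite[\S1]{Via} whether maximal covers of germs exist in mixed
characteristic. They do, by a direct combination of his tameness theorem with the
perfectoid signature of \cite{CLMST}.

\begin{thmD}[Theorem~\ref{mixed}]
A complete local domain with algebraically closed residue field of characteristic $p$
and perfectoid signature $s>0$ has a finite cover of degree at most $1/s$ over which
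all finite flat torsors on big opens extend.
\end{thmD}

Our results concern torsors and vector bundles only. They say nothing about gerbes or
higher cohomology, and we do not claim that $\sX$ commutes with \'etale base change.

\section{Notations, conventions, and preliminaries}

\begin{convention}
Varieties are integral and separated. The order of a finite group scheme $G$ is
denoted by $o(G)$. For a closed point $x\in X$, we let $(R,\m)$ be the henselization
of $\sO_{X,x}$, and a subscript $R$ denotes base change to $\Spec R$. For a reflexive
sheaf $\sE$ we put $\sE_e=(F^{e*}\sE)^{\vee\vee}$.
\end{convention}

\subsection{$F$-signatures}\label{fsig}
Let $A$ be an $F$-finite local domain and $M$ a finite $A$-module. Let $a_e(M)$ be the
largest rank of a free $A$-summand of $F^e_*M$. By \cite[Theorem 4.11]{Tuc},
\begin{equation}\label{tucker}
\lim_{e\to\infty}\frac{a_e(M)}{\operatorname{rank}F^e_*A}
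=\operatorname{rank}M\cdot s(A).
\end{equation}
One has $s(A)\leq1$, with equality if $A$ is regular, and $s(A)>0$ if and only if $A$
is strongly $F$-regular \cite{AL}. The $F$-signature is unchanged by ind-\'etale local
extensions, and $x\mapsto s(x)$ is lower semicontinuous on $X$ \cite{Pol}. Strongly
$F$-regular rings are normal, Cohen--Macaulay, and \emph{splinters}: they split from
every finite extension.

\subsection{Quasitorsors and tame stacks}
Let $T$ be a normal integral excellent scheme, $G$ a finite flat $T$-group scheme, and
$V$ a $G$-torsor over a big open of $T$. The direct image of $\sO_V$ on $T$ is a finite
reflexive algebra. We denote its spectrum by $\overline V$. The action of $G$ extends
to $\overline V$, and the quotient is $T$. We use the following two results.

\begin{theorem}[{\cite[Theorems A and B]{Via}}]\label{tame}
If the local rings of $T$ are splinters, then $[\overline V/G]$ is a tame stack with
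coarse space $T$. That is, its stabilizers are linearly reductive.
\end{theorem}

The stack $[\overline V/G]$ is $\mathbf S_2$, because its flat cover $\overline V$ is.
It agrees with $T$ over a big open, so it is normal and integral. It carries the
$G$-torsor $\overline V\to[\overline V/G]$, which extends $V$.

\begin{theorem}[{\cite[Theorem A and \S4.2]{CR}}]\label{rule}
Let $\Gamma$ be a finite $k$-group scheme acting on a finite local reflexive
$R$-algebra $(S,\n)$. Suppose that $S^\Gamma=R$ and that $\Spec S$ is a torsor over a
big open. If the trace $\Tr\colon S\to R$ is surjective and $\Tr(\n)\subset\m$, then $S$
is a strongly $F$-regular domain and $s(S)=o(\Gamma)s(R)$.
\end{theorem}

For linearly reductive $\Gamma$, the trace is the projection onto the invariants.

\subsection{Boundedness}
A vector bundle on a projective scheme is \emph{numerically flat} if it and its dual
are nef.

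\begin{theorem}\label{bounded}\
\begin{enumerate}
\item \textup{(\cite{La2})} On a normal projective variety of dimension $d$ with ample
divisor $H$, the $H$-semistable reflexive sheaves with fixed rank, fixed
$\ch_1\cdot H^{d-1}$, and $\ch_2\cdot H^{d-2}$ bounded below form a bounded family.
\item \textup{(\cite{FL})} On a projective $k$-scheme, the numerically flat vector
bundles of fixed rank form a bounded family.
\end{enumerate}
\end{theorem}

Passing from $\sE$ to $\sE_e$ multiplies $\ch_i\cdot H^{d-i}$ by $p^{ie}$ for $i=1,2$
\cite{La1}.

\section{The $F$-signature along orbifold covers}\label{s3}

We work in Setup~\ref{setup}, and fix a closed point $x\in X$.

\subsection{Local charts}

\begin{lemma}\label{chart}
Let $\sY$ be an orbifold cover with stabilizer $\Gamma$ over $x$. Then
$\sY_R\cong[\Spec S/\Gamma]$, where $S$ is a strongly $F$-regular local domain, finite
over $R$, whose closed point is fixed by $\Gamma$. Moreover:
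\begin{enumerate}
\item $s(S)=o(\Gamma)s(x)$. In particular $o(\Gamma)\leq1/s(x)$, and $\sY\to X$ is an
isomorphism over $X_{\mathrm{reg}}$.
\item Every vector bundle on $\sY_R$ has the form $S\otimes_kW$, where the
$\Gamma$-module $W$ is its closed fiber. The values of its global sections at the
closed point fill out $W^\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The local structure theorem for tame stacks gives the presentation, with $(S,\n)$
finite and local, $S^\Gamma=R$, and $\n$ stable under $\Gamma$; see
\cite[Theorem 3.2 and Proposition 3.6]{AOV} or \cite[Theorem 4.12]{AHR}. As $\Spec S$
is finite and flat over the normal stack $\sY_R$, the $R$-module $S$ is reflexive. The
projection onto the invariants is surjective and maps $\n$ into $\n\cap R=\m$. So
Theorem~\ref{rule} applies and proves (1).

For (2), use linear reductivity to split equivariantly the surjection from the bundle
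onto $W$. The resulting map from $S\otimes_kW$ is an isomorphism by Nakayama's lemma.
The last assertion is exactness of invariants.
\end{proof}

\subsection{Morphisms of orbifold covers}
For a morphism $h\colon\sY'\to\sY$, let $Z(h)\subset X$ be the complement of the
largest open set over which $h$ is an isomorphism.

\begin{lemma}\label{surj}
The map $\Gamma'\to\Gamma$ induced by $h$ on stabilizers over $x$ is a quotient map. If
$x\in Z(h)$, its kernel $N$ is nontrivial.
\end{lemma}

\begin{proof}
Let $\sW$ be the bundle on $\sY_R$ given by the regular representation $W$ of $\Gamma$.
The two stacks are normal and agree over a big open, so $\sW$ and $h^*\sW$ have the
same global sections. Lemma~\ref{chart}(2) gives $W^{\Gamma'}=W^\Gamma=k$. The
dimension of $W^{\Gamma'}$ is the index of the image of $\Gamma'$, so that image is
$\Gamma$.

Suppose $N$ is trivial. The relative inertia of $h$ is finite over $\sY'$, so it is
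trivial over a neighborhood of $x$ by Nakayama's lemma. There $h$ is representable,
proper and quasi-finite, hence finite. It is birational with normal target, so it is an
isomorphism.
\end{proof}

\begin{theorem}\label{drop}
Keep this notation. If $\eta\notin Z(h)$ specializes to $x$, then
$s(\eta)\geq o(N)\,s(x)$.
\end{theorem}

\begin{proof}
Choose a prime $\p$ of $R$ over $\eta$, so that $s(R_\p)=s(\eta)$. Write
$\sY'_R=[\Spec S'/\Gamma']$ as in Lemma~\ref{chart}.

We claim that $N$ acts freely on $\Spec S'_\p$. Let $\sW$ be as in the previous proof.
Every stabilizer of $\sY_R$ acts faithfully on the corresponding fiber of $\sW$. Since
$h$ is an isomorphism over $\Spec R_\p$, the same holds there for $\sY'_R$ and
$h^*\sW\cong S'\otimes_kW$. Hence the stabilizer in $\Gamma'$ of any geometric point of
$\Spec S'_\p$ acts faithfully on $W$. But $N$ acts trivially on $W$, so it meets that
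stabilizer trivially. This proves the claim.

Thus $S'_\p$ is locally free of rank $o(N)$ over $(S'^N)_\p$. The latter ring is
semilocal, so $S'_\p$ is free over it. Also $R$ is a direct summand of $S'^N$.
Therefore $S'_\p$ has a free $R_\p$-summand of rank $o(N)$.

The $S'$-module $F^e_*S'$ has $a_e(S')$ summands isomorphic to $S'$. After localizing,
$F^e_*S'_\p$ has a free $R_\p$-summand of rank $o(N)a_e(S')$. Both $F^e_*R_\p$ and
$F^e_*S'$ have rank $p^{ed}$ over their respective rings. Dividing by $p^{ed}$ and
applying \eqref{tucker} over $R_\p$ and over $S'$, we obtain
\[
o(\Gamma')\,s(R_\p)\ \geq\ o(N)\,s(S')\ =\ o(N)\,o(\Gamma')\,s(x).\qedhere
\]
\end{proof}

Together with Lemma~\ref{surj}, this proves Theorem A.

\section{On the existence of a maximal orbifold cover}

\subsection{Towers}

\begin{proposition}\label{acc}
In any tower of orbifold covers $h_i\colon\sY_{i+1}\to\sY_i$, $i\geq0$, all but
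finitely many $h_i$ are isomorphisms.
\end{proposition}

\begin{proof}
Put $Z_i=Z(h_i)$. By Lemmas~\ref{chart} and~\ref{surj}, a closed point $x$ lies in at
most $\log_2(1/s(x))$ of the $Z_i$. The $Z_i$ are closed, so every point of $X$ lies in
only finitely many of them.

Suppose that infinitely many $Z_i$ are nonempty. The closures of $\bigcup_{i\geq j}Z_i$
decrease with $j$, so they equal a fixed nonempty closed set $C$ for $j\gg0$. Let
$\eta$ be the generic point of a component of $C$. Fix $j\gg0$ such that
$\eta\notin Z_i$ for all $i\geq j$.

Consider the points $y\in C$ that lie on no other component and satisfy
$s(y)>s(\eta)/2$. By lower semicontinuity they form an open subset of $C$, and it
contains $\eta$. So it meets some $Z_i$ with $i\geq j$, and the intersection contains a
closed point $x$. Now $\eta$ specializes to $x$, and Theorem A gives
$s(\eta)\geq2s(x)$. This is a contradiction.
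\end{proof}

Any two orbifold covers $\sY_1,\sY_2$ are dominated by a third, which we call their
\emph{join}. It is the normalization of the closure of $X_{\mathrm{reg}}$ in
$\sY_1\times_X\sY_2$. Indeed, the join is finite over the fiber product. So its inertia
is finite, and its stabilizers are subgroups of linearly reductive groups. Its coarse
space is finite and birational over $X$, hence equal to $X$.

\begin{theorem}\label{maximal}
There is an orbifold cover $\sX$ that maps to every orbifold cover of $X$. These maps
are unique up to unique isomorphism, so $\sX$ is unique. Its stabilizer at a closed
point $x$ has order at most $1/s(x)$.
\end{theorem}

\begin{proof}
By Proposition~\ref{acc}, there is an orbifold cover $\sX$ such that every morphism of
orbifold covers with target $\sX$ is an isomorphism. Given $\sY$, the join of $\sX$ and
$\sY$ is then isomorphic to $\sX$, which yields $\sX\to\sY$. The scheme of isomorphisms
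between two such maps is finite over $\sX$ and has a unique section over
$X_{\mathrm{reg}}$. This section extends because $\sX$ is normal. The bound is
Lemma~\ref{chart}.
\end{proof}

\subsection{Finite torsors}

\begin{corollary}\label{torsors}
Part \textup{(1)} of the Main Theorem holds.
\end{corollary}

\begin{proof}
Let $V\to U$ be a $G$-torsor. By Theorem~\ref{tame}, $[\overline V/G]$ is an orbifold
cover on which $V$ extends. Pull the extension back to $\sX$. For full faithfulness,
note that the scheme of isomorphisms between two torsors is affine over $\sX$. Its
sections over $U$ therefore extend uniquely.
\end{proof}

\begin{example}
One cannot weaken strong $F$-regularity to $F$-purity. The cone over an ordinary plane
cubic is $F$-pure, and its vertex carries divisor classes of every order $n$ prime to
$p$. Their cyclic covers give orbifold covers with stabilizer $\mu_n$, so there is no
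largest one.
\end{example}

\section{Flat sheaves}\label{s5}

\subsection{A local criterion}
Let $\sE$ be a reflexive sheaf of rank $r$ on $X$. We write $E_e$ for the $R$-module
obtained from $\sE_e$ at a closed point $x$.

\begin{definition}\label{fb}
We say that $\sE$ is \emph{Frobenius bounded at $x$} if there is an integer $n$ with
the following property. For every $e\geq0$ there is $c_e\in R\smallsetminus\m^n$ such
that multiplication by $c_e$ on $E_e$ factors through $R^{\oplus n}$.
\end{definition}

\begin{theorem}\label{criterion}
The following are equivalent.
\begin{enumerate}
\item $\sE$ is Frobenius bounded at every closed point.
\item At every closed point, the modules $E_e$ fall into finitely many isomorphism
classes.
\item The restriction of $\sE$ to some big open extends to a vector bundle on $\sX$.
\end{enumerate}
In this case $\sE$ is the direct image of that bundle, and it is Cohen--Macaulay.
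\end{theorem}

\begin{proof}
(1)$\Rightarrow$(2). Let $I_e\subset R$ be the ideal of elements $c$ such that no
$R$-linear map $F^e_*R\to R$ sends $F^e_*c$ to $1$. These ideals decrease, and their
formation commutes with completion. Their intersection in $\widehat R$ is zero by strong
$F$-regularity. So Chevalley's lemma gives $e_0$ with $I_{e_0}\subset\m^n$.

Fix $e\geq e_0$ and put $a=a_{e-e_0}(R)$. Let $j\geq0$ and $c=c_{j+e}$. Since
$c\notin I_{e_0}$, the map $R\to F^{e_0}_*R$ sending $1$ to $F^{e_0}_*c$ splits. Apply
$F^{e-e_0}_*$ and restrict to a free summand of rank $a$. We get maps
\[
R^{\oplus a}\longrightarrow F^e_*R\xrightarrow{\ F^e_*c\ }F^e_*R
\longrightarrow R^{\oplus a}
\]
whose composite is the identity. Tensor with $E_j$ and take reflexive hulls. The
projection formula on a big open identifies the hull of $E_j\otimes F^e_*R$ with
$F^e_*E_{j+e}$. So the identity of $E_j^{\oplus a}$ factors through multiplication by
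$F^e_*c$ on $F^e_*E_{j+e}$, and hence through $(F^e_*R)^{\oplus n}$.

Thus $E_j^{\oplus a}$ is a summand of $(F^e_*R)^{\oplus n}$, with $a$ and $e$
independent of $j$. Let $M_1,\dots,M_t$ be pairwise nonisomorphic indecomposable
modules, each a summand of some $E_j$. The Krull--Schmidt theorem holds over the
henselian ring $R$, so $\bigoplus_iM_i^{\oplus a}$ is a summand of
$(F^e_*R)^{\oplus n}$. Comparing ranks gives $ta\leq np^{ed}$. Letting $e\to\infty$, we
find
\[
t\leq np^{e_0d}/s(x).
\]
All $E_j$ have rank $r$, so (2) follows.

(2)$\Rightarrow$(3). We first work near $x$, with a variant of the construction of
\cite{LS}. Choose $j<j'$ and an isomorphism $\theta\colon E_{j'}\to E_j$. On a big open
of $\Spec R$ where $E_0$ is locally free, let $Q$ be the scheme of frames $u$ of $E_0$
such that $\theta(F^{j'*}u)=F^{j*}u$. The frames $v$ of $E_j$ with
$\theta(F^{(j'-j)*}v)=v$ form a finite \'etale torsor under
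$\GL_r(\mathbb F_{p^{j'-j}})$. Locally, $u\mapsto F^{j*}u$ is the $j$-th Frobenius of
$\GL_r$, which is finite and faithfully flat. Hence $Q$ is a torsor under the finite
group scheme
\[
G=(F^j)^{-1}\big(\GL_r(\mathbb F_{p^{j'-j}})\big)\subset\GL_r,
\]
and $E_0$ is the associated bundle. Descend $Q$ to a big open of an \'etale
neighborhood of $x$. By Theorem~\ref{tame}, $\sE$ extends to a vector bundle on an
orbifold cover of that neighborhood.

By Lemma~\ref{chart}, after shrinking the neighborhood we may write this cover as
$[\Spec S/\Gamma]$ with $S$ normal, and the bundle as $S\otimes_kW$. Let $N$ be the
kernel of $\Gamma\to\GL(W)$. Replacing $(S,\Gamma)$ by $(S^N,\Gamma/N)$, we may assume
that $W$ is faithful.

We now glue. Let $P^\circ$ be the frame bundle of $\sE$ over a big open of $X$ where it
is locally free. Let $P$ be the spectrum over $X$ of the direct image of
$\sO_{P^\circ}$. It carries an action of $\GL_r$, and its formation commutes with
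\'etale base change. On a chart as above, $\Gamma$ acts freely on
$\Spec S\times\GL(W)$. The quotient is normal, affine and of finite type, and it
contains the pullback of $P^\circ$ as a big open. So it equals the pullback of $P$.
It follows that $P$ is of finite type, and that $[P/\GL_r]$ restricts to
$[\Spec S/\Gamma]$ on the chart. Thus $[P/\GL_r]$ is an orbifold cover of $X$ whose
tautological bundle extends $\sE$. Pull this bundle back to $\sX$.

(3)$\Rightarrow$(2). Write the bundle as $S\otimes_kW$ on a chart of $\sX$. By
reflexivity $E_e=(S\otimes_kW^{(e)})^\Gamma$, where $W^{(e)}$ is the Frobenius twist of
$W$. A finite linearly reductive group scheme has finitely many representations of
dimension $r$, which gives (2). The formula also shows that $E_0$ is a summand of
$S^{\oplus r}$, so it is Cohen--Macaulay.

(2)$\Rightarrow$(1). For any one torsion-free module of rank $r$, multiplication by some
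nonzero element factors through $R^{\oplus r}$. There are finitely many modules to
consider.
\end{proof}

\subsection{Two sources of Frobenius bounded sheaves}

\begin{proposition}\label{family}
If $X$ is projective and the sheaves $\sE_e$ form a bounded family, then $\sE$ is
Frobenius bounded at every closed point.
\end{proposition}

\begin{proof}
There is a coherent sheaf $\sF$ on $X\times T$, with $T$ of finite type over $k$, such
that every $\sE_e$ is a fiber $\sF_t$. By noetherian induction, we may assume that
$T=\Spec B$ is integral, and it suffices to find a bound $n$ valid for the fibers over
a dense open of $T$.

Let $\Spec A$ be an affine neighborhood of $x$, and let $\rho$ be the generic rank of
$\sF$. Clearing denominators gives $0\neq c\in A\otimes_kB$ such that multiplication by
$c$ on $\sF$ factors through a free module of rank $\rho$. Choose $n\geq\rho$ such that
$c$ is nonzero in $(A/\m_x^n)\otimes_kB$. Then $c_t\notin\m_x^n$ for $t$ in a dense
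open, and the factorization restricts to $\sF_t$.
\end{proof}

\begin{proposition}\label{alteration}
Let $f\colon Y\to X$ be a projective alteration. Let $\sV$ be a vector bundle on $Y$
that is numerically flat on the fibers. Suppose that $\sV\cong f^*\sE$ over a big open
of $X$ on which $\sE$ is locally free. Then $\sE$ is Frobenius bounded at every closed
point.
\end{proposition}

\begin{proof}
The scheme $Y_R$ is reduced, and all its components dominate $\Spec R$. Let $Y_0$ be its
closed fiber, $L$ an ample line bundle on $Y_R$, and $\sV_e=F^{e*}\sV$.

\emph{Step 1: there is a power $A$ of $L$ such that $\sV_e\otimes A$ and
$\sV_e^\vee\otimes A$ are globally generated for all $e$.}
By Theorem~\ref{bounded}(2), the bundles $\sV_e|_{Y_0}$ form a bounded family. So they
have resolutions by sums of powers of $L$ in which the exponents of the first
$\dim Y_0+1$ terms are bounded independently of $e$. These resolutions are locally
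split, so they stay exact after tensoring with
\[
\sG=\bigoplus_{i\geq0}\m^i\sO_{Y_R}/\m^{i+1}\sO_{Y_R}.
\]
The sheaf $\sG$ is coherent on $Y_0\times_k\Spec\operatorname{gr}_\m R$. Serre vanishing
on that scheme therefore gives $H^1(Y_0,\sG\otimes\sV_e\otimes L^l)=0$ for all $e$, once
$l$ is large. By the theorem on formal functions, sections of $\sV_e\otimes L^l$ on
$Y_0$ lift to $Y_R$. For large $l$ they generate on $Y_0$ for all $e$, again by
boundedness. Hence they generate on $Y_R$. The same argument applies to $\sV^\vee$.

\emph{Step 2: factorizations on $Y_R$.}
Put $S=H^0(Y_R,\sO_{Y_R})$ and $K=\operatorname{Frac}R$. Fix a discrete valuation $v$
of $K$ centered at $\m$. Let $w_1,\dots,w_t$ be its extensions to the factor fields of
$S\otimes_RK$, with centers $y_i\in Y_R$. As $f$ is generically finite, there is a
section $\alpha$ of $A^{-1}$ that is nonzero at all generic points of $Y_R$.

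The field $k$ is infinite. So by Step 1, we can choose $r$ sections of $\sV_e\otimes A$,
and $r$ sections of $\sV_e^\vee\otimes A$, that form bases at all the $y_i$. Multiplying
them by $\alpha$ gives generic isomorphisms
\[
\sO^{\oplus r}\xrightarrow{\ \sigma\ }\sV_e\xrightarrow{\ \tau\ }\sO^{\oplus r}.
\]
The element $b_e=\det(\tau\sigma)\in S$ satisfies $w_i(b_e)=2r\,w_i(\alpha)$, which is
independent of $e$. Moreover $\sigma\circ\operatorname{adj}(\tau\sigma)\circ\tau$ is
multiplication by $b_e$ on $\sV_e$, as one checks generically.

\emph{Step 3: descent.}
Let $c'_e$ be the norm of $b_e$ from $S\otimes_RK$ to $K$. Since $R$ is normal, the
characteristic polynomial of $b_e$ has coefficients in $R$. So $c'_e$ lies in $R$ and is
a multiple of $b_e$ in $S$. The value $v(c'_e)$ is a fixed linear combination of the
$w_i(b_e)$, so it is independent of $e$.

By the projection formula over a big open, the reflexive hull of $H^0(Y_R,\sV_e)$ is
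$(E_e\otimes_RS)^{\vee\vee}$. Multiplication by $c'_e$ on this module factors through
$(S^{\vee\vee})^{\oplus r}$. Since $R\to S$ splits, $E_e$ is a summand of this module,
so the same holds for $E_e$. Choose $0\neq c\in R$ such that multiplication by $c$ on
$S^{\vee\vee}$ factors through a finite free module. Then multiplication by $c_e=cc'_e$
on $E_e$ factors through a free module of fixed rank. As $v(c_e)$ is constant, there is
$n$ with $c_e\notin\m^n$ for all $e$.
\end{proof}

\begin{corollary}\label{flat}
Parts \textup{(2)} and \textup{(3)} of the Main Theorem hold.
\end{corollary}

\begin{proof}
In (2), every $\sE_e$ is semistable with $\ch_1\cdot H^{d-1}=\ch_2\cdot H^{d-2}=0$.
Apply Theorem~\ref{bounded}(1), Proposition~\ref{family} and Theorem~\ref{criterion}.
In (3), apply Proposition~\ref{alteration} and Theorem~\ref{criterion} to the reflexive
extension of $\sE$.
\end{proof}

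In particular, the sheaves in (2) and (3) are Cohen--Macaulay, and they are locally free
wherever $s(x)>1/2$.

\section{Applications}

\subsection{A finite cover by a variety}

\begin{theorem}\label{scheme}
Work in Setup~\ref{setup}, with $X$ quasi-projective. There is a finite surjection
$g\colon Z\to X$ from a strongly $F$-regular variety with the following property. The
pullback to $g^{-1}(U)$ of every torsor or sheaf in the Main Theorem extends to a torsor
or vector bundle on $Z$.
\end{theorem}

\begin{proof}
Call an orbifold cover \emph{linear} if it has a vector bundle on whose fibers all
stabilizers act faithfully. The covers $[\overline V/G]$ and $[P/\GL_r]$ used above are
linear, and so is the join of two linear covers. As in Theorem~\ref{maximal}, there is a
linear cover $\sX'$ that maps to all linear covers. All our torsors and sheaves extend
to $\sX'$. So it suffices to construct $Z$ with a morphism to $\sX'$. We follow Kresch
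and Vistoli \cite{KV}.

Let $\sW$ be a faithful bundle on $\sX'$, and fix $t>d$. Let $\mathcal P$ be the
projective bundle of $(\sW\oplus\sO)^{\oplus t}$, and let $m$ be its relative dimension.
Its coarse space $\overline P$ is projective over $X$. It is strongly $F$-regular,
because on the charts of Lemma~\ref{chart} its coordinate rings are direct summands of
smooth algebras over strongly $F$-regular rings.

A geometric stabilizer of $\sX'$ has finitely many subgroup schemes. No nontrivial one
acts by scalars on the fiber of $\sW\oplus\sO$, so its fixed locus in the fiber of
$\mathcal P$ has codimension at least $t$. Hence the closed set
$\Sigma\subset\overline P$ of points with nontrivial stabilizer has dimension at most
$d+m-t<m$.

Intersect $\overline P$ with $m$ successive general hypersurfaces of large degree. The
result is finite and surjective over $X$ by \cite[Lemma 3.1]{KV}, and it misses
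$\Sigma$. It has pure dimension $d$ and is strongly $F$-regular by the Bertini theorem
of \cite{SZ}. Let $Z$ be one of its components. As $\mathcal P\to\overline P$ is an
isomorphism outside $\Sigma$, we obtain $Z\to\mathcal P\to\sX'$.
\end{proof}

\subsection{Maximal covers in mixed characteristic}
Now let $R$ be a complete noetherian local domain whose residue field is algebraically
closed of characteristic $p$. Fix a Noether--Cohen normalization of $R$ and a perfectoid
big Cohen--Macaulay $R^+$-algebra $B$. Let $s$ denote the perfectoid signature that they
define on $R$ and on its finite extensions inside $R^+$. We use the following results of
\cite{CLMST}.
\begin{itemize}
\item One has $0\leq s(R)\leq1$. If $s(R)>0$, then $R\to B$ is pure, so $R$ is a normal
splinter. A $\mathbb Q$-Gorenstein BCM-regular ring has $s(R)>0$.
\item Suppose $s(R)>0$. Let $S$ be either a normal local quasi-\'etale extension of $R$,
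or a cyclic cover $\bigoplus_{i=0}^{n-1}R(iD)$ for a divisor $D$ of index exactly $n$,
where $p$ may divide $n$. Then $S$ is a local domain and $s(S)=[S:R]\,s(R)$.
\end{itemize}

\begin{theorem}\label{mixed}
If $s(R)>0$, there is a chain $R=R_0\subsetneq\dots\subsetneq R_t=R^\star$ of normal
local domains, each a Galois quasi-\'etale cover or a cyclic cover of the previous one,
such that:
\begin{enumerate}
\item $s(R^\star)=[R^\star:R]\,s(R)$, and so $[R^\star:R]\leq1/s(R)$;
\item for every finite flat $R^\star$-group scheme $G$, every $G$-torsor over a big open
of $\Spec R^\star$ extends to $\Spec R^\star$.
\end{enumerate}
\end{theorem}

\begin{proof}
As long as the current ring has a nontrivial cover of one of the two kinds, pass to it.
Each step at least doubles $s$, so the process stops. The last ring $R^\star$ satisfies
(1). It is a splinter, its class group is torsion-free, and the big opens of its
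spectrum have no nontrivial connected finite \'etale covers.

Let $V\to U$ be a $G$-torsor as in (2). By Theorem~\ref{tame}, the stack
$\mathcal M=[\overline V/G]$ is tame. The ring $R^\star$ is strictly henselian. So by
\cite[\S2.3 and Theorem 3.2]{AOV}, we have $\mathcal M\cong[T/\Gamma]$, where $T$ is
finite over $R^\star$ and $\Gamma$ is an extension of a constant group $Q$ by a
diagonalizable group $\Delta$. As $T$ is finite and flat over the normal stack
$\mathcal M$, its coordinate ring is reflexive over $R^\star$.

The $Q$-torsor $(T/\Delta)|_U$ is trivial. By reflexivity, $T/\Delta$ is a disjoint union
of copies of $\Spec R^\star$, permuted simply transitively by $Q$. Hence
$\mathcal M\cong[T_1/\Delta]$, where $T_1$ is the preimage of one copy. Write
$\sO(T_1)=\bigoplus_\chi M_\chi$, the sum being over the characters of $\Delta$. Each
$M_\chi$ is reflexive of rank one with torsion class, hence free. The multiplication
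maps $M_\chi\otimes M_\psi\to M_{\chi\psi}$ are isomorphisms over $U$, and therefore
everywhere. So $T_1$ is a $\Delta$-torsor, and $\mathcal M=\Spec R^\star$. This says
that $\overline V\to\Spec R^\star$ is a $G$-torsor.
\end{proof}

\begin{question}
Does Theorem~\ref{maximal} hold for BCM-regular schemes in mixed characteristic?
\end{question}

\end{document}
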